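\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{\bf The $P=W$ identity for Lax operators associated with homogeneous affine Springer fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Log}{\operatorname{Log}}
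\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\begin{document}
\maketitle

\section*{Introduction}
In this article we prove the $P=W$ conjecture for a class of irregular
connections with an arbitrary simple structure group. The class is the one
attached in \cite{BBMY} to homogeneous elliptic affine Springer fibres.
Its Higgs moduli space has the cohomology of the affine Springer fibre, and
its space of Stokes data is the variety of a periodic braid. We show that
the perverse filtration of the first space is the weight filtration of the
second. Such a correspondence was predicted by Trinh \cite{Tr}, and in type
$A$ by Shende, Treumann and Zaslow \cite{STZ}.

We start from an idea of Noumi and Yamada \cite{NY}. They obtained the sixth
Painlev\'e equation from an operator $z\partial_z+M$ with $M$ in a Borel
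subalgebra of a loop algebra, so that the whole affine Weyl group acts by
gauge transformations. All the operators of our class have this form. After
stating the result in Section 1, we show in Section 2 that the logarithms of
their Schlesinger transformations produce an action of $\mathfrak{sl}(2)$
which splits the perverse filtration. Section 3 gives a second action of
$\mathfrak{sl}(2)$, which splits the weight filtration. In Section 4 we
compare the two by an asymptotic study of the linear problem. Neither
harmonic metrics nor generators of the cohomology ring are used. For the
origin of the conjecture, see \cite{dCHM}.

\section{Lax operators and their Stokes data}
Let $G$ be a simply connected simple complex group of rank $r$, with Borel
subgroup $B=TU$, root system $\Phi$, Weyl group $\CW$ and coroot lattice
$Q^\vee$. We fix an invariant form $(\,,\,)$ on $\fg$. Cohomology is taken
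with complex coefficients.

Let $d,m$ be coprime positive integers. We put $\xi=d\rho^\vee$, and grade
$\fL=\fg((z^{-1}))$ by $\deg z=m$ and $\deg\fg_\alpha=\alpha(\xi)$. Fix a
regular semisimple element $\psi\in\fL_d$, with centralizer $\fz$, and set
\begin{equation}
w=z^{1/m},\qquad \psi_1=\psi|_{z=1},\qquad \sigma=\exp(2\pi i\xi/m).
\end{equation}
Then $\Ad(w^\xi)\psi=w^d\psi_1$, so $\sigma$ normalizes the Cartan subalgebra
containing $\psi_1$. We assume throughout that $\psi$ is {\em elliptic}:
$\sigma$ fixes no nonzero vector of this subalgebra, or equivalently
$\fz_0=0$. Such a $\psi$ exists when $m$ is a regular elliptic number of
$\CW$, for instance the Coxeter number. We put
\begin{equation}
\ell=\frac dm|\Phi|,\qquad 2n=\ell-r .
\end{equation}

Let $K$ be the pro-unipotent group with Lie algebra $\fL_{\le-d}+\fz_{<0}$.
Consider a $G$-bundle on the affine $z$-line, with a $B$-reduction at $z=0$
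and a $K$-orbit of frames over $\BC((z^{-1}))$. By a {\em Lax operator} on it
we mean an $\hbar$-connection
\begin{equation}\label{eq:Lax}
\nabla=\hbar\,z\partial_z+M
\end{equation}
such that $M\in\mathfrak b+z\fg[z]$ in a global frame adapted to the
reduction, and $M\in\psi+\fL_{\le0}$ in the given frames at infinity. Let
$\lambda\in\ft$ be the diagonal part of $M(0)$. We denote the moduli space of
these objects by $\CM$, and its fibre over $(\hbar,\lambda)$ by
$\CM_{\hbar,\lambda}$. A dot will indicate a parameter which is left free.
The group $\BC^*$ acts on $\CM$ by
\begin{equation}\label{eq:scale}
s\cdot(\hbar,M(z))=\big(s^d\hbar,\ s^d\Ad(s^{-\xi})M(s^{-m}z)\big).
\end{equation}
For $\hbar=0$, the invariant polynomials of $M$ define the Hitchin map
$\chi:\CM_{0,\bullet}\to\CA^+$. The action contracts the affine space $\CA^+$
to the point $\chi(\psi)$, which we take as its origin. Let
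$\CA\subset\CA^+$ be the subspace where $M(0)$ is nilpotent.

\begin{proposition}[\cite{BBMY}]\label{prop:BBMY}
$(1)$ $\CM$ is a separated algebraic space, smooth of relative dimension $2n$
over $\BC\times\ft$. Every $\BC^*$-orbit has a limit as $s\to0$.

$(2)$ The map $\chi$ is proper, $\dim\CA=n$, and the affine Springer fibre
$\Fl_\psi$ maps homeomorphically onto $\chi^{-1}(0)$.

$(3)$ The restrictions from $H^*(\CM_{\bullet,0})$ to $H^*(\CM_{0,0})$,
$H^*(\CM_{1,0})$ and $H^*(\Fl_\psi)$ are isomorphisms.
\end{proposition}

We have stated (1) and (2) with $\lambda$ varying. The arguments are the same
as for $\lambda=0$. The obstruction space is dual to the space of
infinitesimal automorphisms, which is zero. Separatedness and properness
follow from the usual valuative argument for stable objects, since by
ellipticity no object has an invariant parabolic reduction.

We write $V$ for the common cohomology in (3). The map
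$\chi:\CM_{0,0}\to\CA$ defines the {\em perverse filtration}
$P_0\subset\cdots\subset P_{2n}=V$. By \cite[Theorem 4.1.1]{dCM},
\begin{equation}\label{eq:flag}
P_kV^i=\ker\big(V^i\to H^i(\chi^{-1}(A_{i-k-1}))\big),
\end{equation}
where $A_j\subset\CA$ is a general affine subspace of dimension $j$.

We next recall the Stokes data, assuming $\hbar>0$. Put
$D=z\partial_z+\xi/m$. Then $\ad\psi$ is invertible on $[\psi,\fL]$, and
$\ad D$ is invertible on $\fz$. By induction on the degree, there is exactly
one frame in the given $K$-orbit in which $\nabla=\hbar D+\psi$. In this frame
we have the formal solution
\begin{equation}\label{eq:formal}
w^{-\xi}\exp(-q/\hbar),\qquad q=\frac md\,w^d\psi_1 .
\end{equation}
A direction is {\em singular} if $\alpha(q)>0$ on it for some root $\alpha$
of the torus centralizing $\psi_1$. Number the intervals between singular
directions by $j\in\BZ$, and let $\kappa$ be the number of intervals in one
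turn of $z$. The $j$-th interval has a canonical solution $\Psi_j$ asymptotic
to \eqref{eq:formal}. It also has a Borel subgroup $B_j$, whose roots are
those with $\operatorname{Im}\alpha(q)<0$. If $U_j$ is its unipotent radical
and $U_j^-$ the opposite one, then
\begin{equation}
\Psi_j=\Psi_{j-1}S_j,\qquad S_j\in U_{j-1}\cap U_j^-,\qquad
B_{j+\kappa}=\sigma B_j\sigma^{-1},
\end{equation}
and the monodromy of $\Psi_0$ is the inverse of $S_1\cdots S_\kappa\sigma$.

When dealing with Stokes data, we identify the centralizer of $\psi_1$ with
$T$ and $B_0$ with $B$. Refine $B_0,\ldots,B_\kappa$ to a gallery, of type
$(i_1,\ldots,i_\ell)$ say. Let $e_i(a)$ be the simple root subgroups and
$\dot s_i$ the usual lifts of the simple reflections. By ellipticity we can
choose the pinning so that $\sigma=\dot s_{i_1}\cdots\dot s_{i_\ell}$. The
Stokes multipliers then have coordinates $a=(a_1,\ldots,a_\ell)$ in which
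\begin{equation}
S_1\cdots S_\kappa\,\sigma=b(a)
=e_{i_1}(a_1)\dot s_{i_1}\cdots e_{i_\ell}(a_\ell)\dot s_{i_\ell}.
\end{equation}
The {\em Betti space} is the variety
\begin{equation}
\CB=\{(a,B')\in\BC^\ell\times G/B\mid
b(a)\mbox{ lies in the unipotent radical of }B'\}.
\end{equation}

\begin{proposition}\label{prop:RH}
For $\hbar>0$, the monodromy map $\CM_{\hbar,0}\to\CB$ is biholomorphic. It
is unchanged by the action \eqref{eq:scale} of $s>0$.
\end{proposition}
\begin{proof}
We have just seen that the $K$-orbit of frames amounts to a formal
isomorphism with $\hbar D+\psi$. By the Malgrange--Sibuya theorem
\cite{BV,Bo}, germs at $\infty$ with such an isomorphism are classified, also
in holomorphic families, by their Stokes multipliers, and these are
arbitrary. A germ extends uniquely to a local system on $\BC^*$. If the
monodromy is unipotent, there is a unique logarithmic extension at $0$ with
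nilpotent residue. The residue lies in the same Borel subgroups as the
monodromy. Together with GAGA, this gives the inverse map. The last assertion
holds because \eqref{eq:scale} carries the formal solution \eqref{eq:formal}
for $\hbar$ to the one for $s^d\hbar$.
\end{proof}

This is the elliptic case of the Riemann--Hilbert conjecture of \cite{BBMY}.
It identifies $V$ with $H^*(\CB)$, so $V$ acquires a mixed Hodge structure,
with {\em weight filtration} $W$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $G$ and every homogeneous elliptic $\psi$, we have
\begin{equation}
P_kV=W_{2k}V=W_{2k+1}V\qquad(k\in\BZ)
\end{equation}
on $V=H^*(\Fl_\psi)=H^*(\CB)$.
\end{theorem}

\begin{remark}
The operator of \cite{NY} belongs to the case $\fg=\mathfrak{so}(8)$,
$d/m=1/4$, $n=1$. It has degree at most one for the gradation of type
$(1,1,0,1,1)$ (see \cite{FS}), which is conjugate to ours.
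\end{remark}

\begin{remark}
For compact curves, $P=W$ was proved for $GL(n)$ in \cite{MS} and
\cite{HMMS}; the latter paper also treats parabolic bundles. The case of
$SL(n)$ was completed in \cite{Op}, and general reductive groups are the
subject of the recent preprints \cite{Su,Fu}. As far as we know, these works
do not treat irregular singularities. In the irregular case, Szab\'o
\cite{Sz} proved $P=W$ for the Painlev\'e spaces of rank two. In type $A$
our braids close to torus knots, and their homology was matched with
representations of Cherednik algebras by Ma \cite{Ma}, by a different method.
In other types $V$ may have odd cohomology, and it is then not generated by
Chern classes.
\end{remark}

\section{Discrete symmetry and the perverse filtration}
Let $E_k,F_k$ $(k=0,\ldots,r)$ be the Chevalley generators of the loop
algebra. In a global frame we write
$M=\lambda+\sum_k\varphi_kE_k+\cdots$, and we denote by $\alpha_k$ the value
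of the $k$-th simple affine root on $\hbar z\partial_z+\lambda$. As in
\cite{NY}, the gauge transformation
\begin{equation}\label{eq:BT}
s_k(\nabla)=G_k\nabla G_k^{-1},\qquad
G_k=\exp\Big(\frac{\alpha_k}{\varphi_k}F_k\Big),
\end{equation}
gives another Lax operator, with $\lambda$ reflected in the $k$-th wall.

We need these B\"acklund transformations for $\hbar=0$, in a form which
survives when $\varphi_k$ or $\lambda$ vanishes. Consider the map from
$\CM_{0,\bullet}$ which weakens the Iwahori structure at $z=0$ to the minimal
parahoric structure of type $k$. It is a base change of the Grothendieck map
$\widetilde{\mathfrak l}_k\to\mathfrak l_k$ of the Levi factor. Where
$\alpha_k\ne0$ it is an unramified double covering, and \eqref{eq:BT} is its
deck transformation. Writing the translation by $\mu\in Q^\vee$ as a word in
the $s_k$, we obtain for regular $\lambda$ an automorphism $T_\mu$ of
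$\CM_{0,\lambda}$ which preserves $\chi$. This is a {\em Schlesinger
transformation}.

The deck transformation extends to an involution of the direct image of the
constant sheaf of $\widetilde{\mathfrak l}_k$. By base change, $s_k$ and
$T_\mu$ act $\BC^*$-equivariantly on $R\chi_*\BC$ over the whole of $\CA^+$.
Over the origin this is Lusztig's action \cite{Lu} of the affine Weyl group
on $V$ and on
\begin{equation}
H=H^*_{\BC^*}(\Fl_\psi)=H^*_{\BC^*}(\CM_{0,0}).
\end{equation}

Each affine weight $\Lambda$ defines a line bundle $\CL_\Lambda$ on $\CM$,
and $s_k^*\CL_\Lambda\simeq\CL_{s_k\Lambda}$ where $\alpha_k\ne0$. Let
$x_1,\ldots,x_r$ be the classes corresponding to an orthonormal basis of
$\ft^*$. Let $\delta$ be the class of the null root; it is a nonzero multiple
of the equivariant parameter. The cohomology of the smooth space $\CM_{0,0}$
is pure, because $\Fl_\psi$ is projective. Hence $H$ is free over
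$\BC[\delta]$, and $V=H/\delta H$. By the equivariant decomposition theorem,
the perverse filtration $P_kH$ consists of direct summands, and
$P_kV=P_kH/\delta P_kH$. We use two known facts.

\smallskip\noindent
(A) \cite[\S3.3]{OY} The affine Weyl group, the $x_i$ and $\delta$ act on $H$
through the trigonometric Cherednik algebra with parameter $c=\pm d/m$. For a
suitable nonzero multiple $\eta$ of the class of the determinant line bundle,
\begin{equation}\label{eq:Cas}
\CC:=x_1^2+\cdots+x_r^2=2\delta\eta+c_0\delta^2\qquad(c_0\in\BC).
\end{equation}
On $V$, conjugation by the affine Weyl group transforms the classes
$c_1(\CL_\Lambda)$ as it transforms the weights $\Lambda$.

\smallskip\noindent
(B) \cite[Theorem 1]{Y} The algebra $\BC[Q^\vee]^{\CW}$ acts on $V$ through
the group algebra of the component group of the centralizer of $\psi$ in
$G((z))$. For elliptic $\psi$ this group is finite and abelian, so the action
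is semisimple.

\begin{theorem}\label{thm:P}
The operator $\eta$ on $V$ is the raising operator of an
$\mathfrak{sl}(2)$-triple whose neutral element $h$ splits $P$. More
precisely, $P_kV$ is the sum of the eigenspaces of $h$ with eigenvalues
$\le k-n$.
\end{theorem}

We begin with a lemma. Statements of this kind were obtained in \cite{Y2,OY}
from the action of the Picard stack; here it follows from \eqref{eq:BT}.

\begin{lemma}\label{lem:low}
A power of $T_\mu$ acts trivially on $\Gr^PH$.
\end{lemma}
\begin{proof}
Choose $\CL=\CL_\Lambda$ ample on the affine flag variety. It is ample on
$\chi^{-1}(0)$, hence on the nearby fibres, and hence on all fibres by
\eqref{eq:scale}.

Let $\lambda$ be regular. Then $(T_\mu^k)^*\CL=\CL\otimes\CL'^{\,k}$ for all
$k\in\BZ$, with a fixed line bundle $\CL'$. All these bundles have positive
degree on every curve in a fibre of $\chi$, so $\CL'$ is numerically trivial
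on the fibres. Thus the graphs of the $T_\mu^k$ on a fibre have the same
Hilbert polynomial, and they lie in finitely many components of its
automorphism group. Therefore $T_\mu$ has finite order on the cohomology of
the fibre.

Let $\lambda$ run over $\BC^*\lambda_0$ and its conjugates under $\CW$, with
$\lambda_0$ regular. By constructibility, one power $T_\mu^N$ acts trivially
on all stalks of $R\chi_*\BC$ there. By the decomposition theorem \cite{BBD},
the perverse cohomology sheaves are semisimple, and their stalks are
subquotients of these stalks. An endomorphism of a semisimple perverse sheaf
is determined by its action on stalks. So $T_\mu^N$ is trivial on the perverse
cohomology sheaves.

Now take nearby cycles along $\BC\lambda_0\to\ft/\CW$. Since $\chi$ is proper
and $\CM_{0,\bullet}$ is smooth over $\ft$, we obtain $|\CW|$ copies of
$R\chi_*\BC|_\CA$, and the specialization map is the diagonal. This map
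commutes with $T_\mu$, and nearby cycles are exact for the perverse
$t$-structure. Hence $T_\mu^N$ is trivial on the perverse cohomology sheaves
over $\CA$. The same holds equivariantly, because forgetting the
$\BC^*$-action on perverse sheaves is faithful.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
Put $y_\mu=\frac1N\log T_\mu^N$, and extend it linearly to $\mu\in\ft$. By the
lemma, $y_\mu P_kH\subset P_{k-1}H$. Let $y_1,\ldots,y_r$ correspond to an
orthonormal basis, and set
\begin{equation}
Y=\tfrac12(y_1^2+\cdots+y_r^2).
\end{equation}
The algebra $\BC[Q^\vee]$ acts on $H$ through a finite dimensional quotient,
and $Y$ is a nilpotent $\CW$-invariant element of this quotient. By (B), $Y$
is zero on $V$. We can therefore write $Y=-\delta f$, where $f$ is an operator
on $H$ with $fP_k\subset P_{k-2}$.

We compute the commutators of $\CC$ and $Y$ in the Dunkl representation of
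the Cherednik algebra on the torus $\operatorname{Spec}\BC[Q^\vee]$. It is
faithful, and we complete it along the finite support of $H$. There the $y_i$
are local coordinates. After the usual conjugation by a power of the Weyl
denominator, $\CC$ is the Calogero--Sutherland operator with exchange terms
(see \cite{He}):
\begin{equation}
\CC=\delta^2(\Delta-u),\qquad \Delta=\sum_i\partial_{y_i}^2,\qquad
u=\sum_{\alpha>0}
\frac{(\alpha^\vee,\alpha^\vee)\,c\,(c-s_\alpha)}
{T_{\alpha^\vee}+T_{\alpha^\vee}^{-1}-2}.
\end{equation}
With $\vartheta=\sum y_i\partial_{y_i}$ we have
\begin{equation}
[\Delta-u,Y]=2\vartheta+r,\qquad
[\Delta-u,2\vartheta]=4(\Delta-u)+2\big(\vartheta(u)+2u\big).
\end{equation}
Each denominator in $u$ is either a unit or of the form
$y_{\alpha^\vee}^2+O(y_{\alpha^\vee}^4)$. The polar part of $u$ is thus
homogeneous of degree $-2$, and $\vartheta(u)+2u$ has no poles. It follows that
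$[\CC,[\CC,Y]]\equiv4\delta^2\CC$ modulo $\delta^4\operatorname{End}H$.
Substituting \eqref{eq:Cas} and dividing by $\delta^3$, we obtain on $V$
\begin{equation}\label{eq:sl2}
[\eta,[\eta,f]]=-2\eta .
\end{equation}

By (A), each $x_i$ acts on $V$ as a linear combination of the operators
$T_\mu^N\eta T_\mu^{-N}-\eta$. Since $\eta P_k\subset P_{k+2}$, the lemma gives
$x_iP_k\subset P_{k+1}$. Hence the relatively ample class $c_1(\CL)$ induces a
multiple of $\eta$ on $\Gr^PV$. By the relative hard Lefschetz theorem
\cite{BBD}, there is a triple $(\eta,h_0,f_0)$ on $\Gr^PV$ with $h_0=k-n$ on
$\Gr^P_k$.

The operator $\Gr f-f_0$ has weight $-2$, and it is killed by $(\ad\eta)^2$
in view of \eqref{eq:sl2}. So it is zero. Consequently $h=[\eta,f]$ preserves
$P$ and induces $h_0$. In particular $h$ is diagonalizable and splits $P$.
Since $[h,\eta]=2\eta$, this splitting identifies $(V,\eta,h)$ with
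$(\Gr^PV,\eta,h_0)$, and the theorem follows.
\end{proof}

\begin{remark}
An $\mathfrak{sl}(2)$ coming from the rational Cherednik algebra was used on
the associated graded module in \cite{OY}. The idea of approaching $P=W$
through a triple acting on the cohomology itself is due to \cite{HMMS}.
Theorem \ref{thm:P} also shows that $P$ is determined by the B\"acklund
transformations and $\eta$ alone.
\end{remark}

\section{The weight filtration of the Betti space}
\begin{theorem}\label{thm:W}
The mixed Hodge structure $H^*(\CB)$ is of Tate type, $\eta$ is of type
$(2,2)$, and $\eta^j:\Gr^W_{2n-2j}V\to\Gr^W_{2n+2j}V$ is bijective for all
$j\ge0$.
\end{theorem}

We adapt to $G$ the method of Mellit \cite{Me}, which is based on Deodhar's
decomposition \cite{De}. Let $X$ be the variety of triples
$(a,u,B')\in\BC^\ell\times U\times G/B$ such that $g=b(a)u$ lies in the
unipotent radical of $B'$. It contains $\CB$ as the locus $u=1$. The next lemma
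is a form of the splitting of Stokes filtrations; compare \cite{Bo2,HL}.

\begin{lemma}\label{lem:split}
$X\simeq U\times\CB$.
\end{lemma}
\begin{proof}
Put $g_j=S_1\cdots S_j$. A pair $(a,u)$ is the same as an element $g$ together
with a chain of Borel subgroups $(C_j)_{j\in\BZ}$ such that $C_0=B$,
$C_{j+\kappa}=g\cdot C_j$, and $(C_{j-1},C_j)$ is in the same relative
position as $(B_{j-1},B_j)$. The correspondence is $C_j=g_j\cdot B_j$ for
$0\le j\le\kappa$. Thus $U$ acts on $X$ by conjugation.

Let $l$ be the number of intervals over which $q$ changes into $-q$. Any $l$
consecutive steps form a minimal gallery, so $C_{j-l}$ is opposite to $C_j$.
Each $U$-orbit is therefore free and contains exactly one point with
$C_{-l}=B_{-l}$. We show that this condition means $u=1$. Note that $S_j$
belongs to $B_{j-1},\ldots,B_{j-l}$.

If $u=1$, then $C_j=g_j\cdot B_j$ for all $j$, with $S_j$ continued
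periodically, and so $C_{-l}=B_{-l}$. Conversely, suppose $C_{-l}=B_{-l}$. By
the uniqueness of minimal galleries of given type, we obtain inductively
$C_{j-l}=g_{j-1}\cdot B_{j-l}=g_j\cdot B_{j-l}$. For $j=\kappa$ this says
$b(a)u\cdot B_{-l}=b(a)\cdot B_{-l}$, whence $u\in U\cap B_{-l}=\{1\}$.
\end{proof}

Since $G$ is generated by unipotent elements, there is a polynomial path
$\pi(t)$ with $\pi(0)=\sigma^{-1}$ and $\pi(1)=1$. On $X$ we define a family of
loops
\begin{equation}\label{eq:loop}
\gamma(t)=\exp(-t\log g)\,b(ta)\,\exp(t\log u)\,\pi(t),\qquad
\gamma(0)=\gamma(1)=1 .
\end{equation}
Let $\Theta$ be the bi-invariant $3$-form on $G$.

\begin{lemma}\label{lem:eta}
The class $\eta$ is a nonzero multiple of $\int_0^1\gamma^*\Theta$, and it is
of type $(2,2)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:split} we may assume $u=1$. A frame at infinity extends our
bundle to $\BP^1$. By Grothendieck--Riemann--Roch, $\eta$ is a nonzero multiple
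of the integral over $\BP^1$ of the characteristic class of degree four. This
is the integral of $\Theta$ along the clutching loop.

The frames $\Psi_je^{q/\hbar}w^\xi$ are asymptotic to the formal frame. They
remain so if we join consecutive ones by means of $\exp(t\log S_j)$. This gives
a continuous frame on a large circle, with which we compute the clutching loop.
In a global frame, $\Psi_0$ is an entire function times
$\exp(-\log g\cdot\log z/2\pi i)$. We contract the entire function to its value
at $0$, and $e^{q/\hbar}$ to $1$. Factors which depend only on the point of
$\CB$, or only on $t$, do not contribute, because the class of $\Theta$ is
primitive. What remains is homotopic to \eqref{eq:loop}.

Finally, $\gamma$ is a morphism to $G$ from the product of $X$ with the nodal
curve $\BC/(0\sim1)$. The $H^1$ of this curve has type $(0,0)$, and $H^3(G)$
has type $(2,2)$.
\end{proof}

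\begin{proof}[Proof of Theorem \ref{thm:W}]
Call a locally closed subset of $X$ {\em Lefschetz with centre $e$} if its
compactly supported cohomology is of Tate type and
$\eta^j:\Gr^W_{e-2j}\to\Gr^W_{e+2j}$ is bijective on it for all $j\ge0$. This
property passes to kernels, cokernels and extensions, and hence from a closed
subset and its complement to their union. Put $N=\dim U$. By Lemma
\ref{lem:split} and Poincar\'e duality, it suffices to decompose $X$ in this
way into Lefschetz pieces with centre $2n+2N$.

First we fix the Bruhat cell of $B'$. Using the action of $U$, we move $B'$ to
$\dot v^{-1}B\dot v$, with $v\in\CW$. The condition on $(a,u)$ becomes
$\dot v\,b(a)u\in U\dot v$. The stratum is thus a bundle of $N$-dimensional
affine spaces over the set of all $a$ with $\dot v\,b(a)\in U\dot vU$.

Next we multiply $\dot v$ by the factors of $b(a)$ one at a time. Suppose the
partial product is $u_1\tau\dot v'u_2$, with $u_1,u_2\in U$ and $\tau\in T$.
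For the next factor we have
$u_2\,e_i(a_k)\dot s_i=e_i(c)\dot s_i\,u_2'$, where $c-a_k$ depends only on the
earlier variables. There are three cases.
\begin{itemize}
\item If $v'\alpha_i>0$, then $v'$ changes to $v's_i$ for every $c\in\BC$.
\item If $v'\alpha_i<0$ and $c=0$, then $v'$ changes to $v's_i$.
\item If $v'\alpha_i<0$ and $c\ne0$, then $v'$ is unchanged, and $\tau$ is
multiplied by $\beta^\vee(c)$, where $\beta=v'\alpha_i$.
\end{itemize}
The last case follows from the identity
\begin{equation}\label{eq:rankone}
e_i(c)\dot s_i=e_{-i}(c^{-1})\,\alpha_i^\vee(c)\,e_i(-c^{-1}).
\end{equation}
In the first two cases $\tau$ changes at most by a constant.

Fix a sequence of cases which leads from $v$ back to $v$. If the third case
occurs $p$ times, each of the other two occurs $(\ell-p)/2$ times. Let
$\beta_1,\ldots,\beta_p$ and $c_1,\ldots,c_p$ be the roots and variables of the
third case. In $\CW$ we have
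\begin{equation}\label{eq:ell}
s_{\beta_1}\cdots s_{\beta_p}=v\sigma v^{-1}.
\end{equation}
This element has no fixed vector, so the $\beta_j^\vee$ span $\ft$. The
corresponding piece of $X$ is $\BC^{N+(\ell-p)/2}\times T'$, where
$T'\subset(\BC^*)^p$ is defined by $\tau=1$. It is a finite union of cosets of
a torus of dimension $p-r$. Since $(p-r)+2N+(\ell-p)=2n+2N$, it remains to show
that $\eta|_{T'}$ is the class of a nondegenerate invariant $2$-form.

For maps $f_1,f_2$ to $G$, put
$(f_1|f_2)=(f_1^{-1}df_1\wedge df_2\,f_2^{-1})$. This is a $2$-cocycle with
values in $2$-forms, so it defines a central extension of the group of maps.
We denote by $\hat f$ the lift $(f,0)$. For a suitable normalization of
$\Theta$, we have the Polyakov--Wiegmann formula
\begin{equation}
(f_1f_2)^*\Theta=f_1^*\Theta+f_2^*\Theta+d(f_1|f_2).
\end{equation}
Over $T'$, every factor of \eqref{eq:loop} takes values in a fixed unipotent
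subgroup or depends only on $t$, so it pulls $\Theta$ back to zero. Hence
$\int_0^1\gamma^*\Theta$ is represented, up to sign, by the $2$-form $\omega$
obtained by multiplying the lifts of the factors in $g^{-1}b(a)u=1$.

The cocycle $(f_1|f_2)$ vanishes if one of the maps is constant. It vanishes if
both take values in $B$ and one of them in $U$. It also vanishes if both are
functions of one and the same variable. Therefore all the steps above,
including \eqref{eq:rankone}, remain valid for the lifts. The only contribution
comes from the ordered product of the lifts of the $\beta_j^\vee(c_j)$, and we
find
\begin{equation}
\omega=\sum_{i<j}(\beta_i^\vee,\beta_j^\vee)\,d\log c_i\wedge d\log c_j .
\end{equation}

The tangent space of $T'$ consists of the vectors $(t_j)$ with
$\sum t_j\beta_j^\vee=0$. Suppose $(t_j)$ is in the radical of $\omega$, and
put $X_j=\sum_{i\le j}t_i\beta_i^\vee$. Then the linear form
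$(t'_j)\mapsto\sum_jt'_j(\beta_j^\vee,X_{j-1}+X_j)$ vanishes on the tangent
space. So there is $Z_0\in\ft$ such that the vectors $Z_j=Z_0+X_j$ satisfy
$(\beta_j^\vee,Z_{j-1}+Z_j)=0$ for all $j$. This means
$Z_j=s_{\beta_j}Z_{j-1}$. As $Z_p=Z_0$, it follows from \eqref{eq:ell} that
$Z_0=0$. Then all $Z_j$, and hence all $t_j$, are zero.
\end{proof}

\section{The linear problem as $\hbar\to0$}
\begin{theorem}\label{thm:sub}
Each $P_kV$ is a mixed Hodge substructure of $H^*(\CB)$.
\end{theorem}

Let $\CN$ be the part of $\CM_{\bullet,0}$ where $\hbar$ is real and
nonnegative. It is a manifold with boundary $\CM_{0,0}$, and by Proposition
\ref{prop:RH} its interior is $\CB\times(0,\infty)$. We shall show that the
Hitchin map on the boundary can be read from the exponential growth of the
Stokes multipliers. We use limits of norms, in the spirit of the harmonic maps
to buildings of \cite{KNPS}.

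For $A\in\CA$, a Higgs field with invariants $A$ is conjugate near $z=\infty$
to a series $\Lambda_A=w^d\psi_1+O(w^{-1})$ with values in $\ft$. There is no
constant term, because it would be fixed by $\sigma$. We put
\begin{equation}
Q_A=\int\Lambda_A\frac{dz}z=q+O(w^{-1}),
\end{equation}
so that $Q_0=q$. Clearly $Q_A$ determines $A$.

\begin{lemma}\label{lem:WKB}
Let $\nabla_\nu$ be a sequence in the interior of $\CN$ which converges to a
point of $\chi^{-1}(A)$.

$(1)$ Every point of $\BC^*$, with finitely many exceptions, has a
neighbourhood on which $\nabla_\nu$ has a solution
$\Gamma_\nu\exp(-Q_\nu/\hbar_\nu)$. Here $\Gamma_\nu$ stays in a compact subset
of $G$, and $Q_\nu$ converges to a primitive of a branch of $\Lambda_A\,dz/z$.

$(2)$ For $|z|$ larger than a constant independent of $\nu$, the canonical
solution $\Psi_j$ has the same form on a sector containing the closed $j$-th
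interval, with $w^\xi\Gamma_\nu$ bounded and $Q_\nu\to Q_A$.
\end{lemma}
\begin{proof}
This is the classical WKB construction. Near a point where the limiting Higgs
field is regular semisimple, we diagonalize $M_\nu$. The operator becomes
$\hbar z\partial_z+\Lambda+\hbar R$, where $\Lambda=\Lambda_\nu$ converges and
$R$ is bounded. Put $Q=\int\Lambda\,dz/z$. Then $e^Ze^{-Q/\hbar}$ is a solution
if
\begin{equation}\label{eq:Ric}
z\partial_zZ+\hbar^{-1}[\Lambda,Z]=-\frac{\ad Z}{e^{\ad Z}-1}\,R .
\end{equation}
We integrate the component of each root $\alpha$ along paths on which
$\operatorname{Re}\alpha(Q)$ increases. The kernel of the resulting integral
equation has modulus at most one. So the equation is a contraction, uniformly
in $\hbar$, as soon as $\int|R|\,|dz/z|$ is small along the paths.

For (1), take a small thin rhombus whose long diagonal has a general direction.
As paths, use the segments issuing from one or the other end of that diagonal.

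For (2), we may choose the frames at infinity convergent and continuous in the
moduli, since $K$ contains a congruence subgroup. After the gauge
transformation $w^\xi$ we have $M_\nu=w^d\psi_1+O(1)$ uniformly.
Diagonalizing, we get $\Lambda=w^d\psi_1+O(w^{-1})$ and $R=O(w^{-1})$. In the
variable $w^d$, take a remote half-plane whose central direction lies in the
$j$-th interval. Each $\operatorname{Re}\alpha(q)$ takes both signs on the
directions interior to this half-plane, so we may use rays coming from infinity
as paths. For the same reason, only one solution is asymptotic to
\eqref{eq:formal} there. Thus we obtain $\Psi_j$.
\end{proof}

Let $\BK\supset\BQ$ be a field with a non-archimedean absolute value which is
trivial on $\BQ$. A point $a\in\BK^\ell$ defines, through the adjoint
representation, a $\BK$-local system $\CS_a$ on $\BC^*$. It has a distinguished
basis for each interval, namely $\Ad\Psi_j$ applied to a Chevalley basis. Each
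vector $e$ of such a basis has a weight $\alpha\in\Phi\cup\{0\}$.

By a {\em norm of type $A$} on $\CS_a$ we mean a family of non-archimedean
norms $\|\cdot\|_z$ on the stalks, defined for $z$ outside a finite set, with
the following two properties. Locally there is a flat orthogonal basis, indexed
in the same way, such that
\begin{equation}\label{eq:norm}
\log\|e\|_z=-\operatorname{Re}\alpha(Q(z)),
\end{equation}
where $Q$ is a primitive of a branch of $\Lambda_A\,dz/z$. For large $z$ in the
closed $j$-th interval, one can take the distinguished basis and $Q=Q_A$.

\begin{lemma}\label{lem:max}
If $\CS_a$ has norms of types $A$ and $A'$, then $A=A'$. If $|a_i|\le1$ for all
$i$, then $\CS_a$ has a norm of type $0$.
\end{lemma}
\begin{proof}
Let $\varrho(z)$ be the logarithm of the operator norm of the identity, from
the first norm to the second. It is single valued. By \eqref{eq:norm} it is
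locally a maximum of finitely many harmonic functions, so it is subharmonic.
Its differential is bounded by a constant times
$(|\Lambda_A|+|\Lambda_{A'}|)\,|dz/z|$. Hence $\varrho$ is bounded near the
exceptional points. It is also bounded near $0$, where $\Lambda_A$ and
$\Lambda_{A'}$ are $O(|z|^\epsilon)$ because the residues are nilpotent. So
$\varrho$ extends to a subharmonic function on $\BC$.

For large $z$ we have
\begin{equation}
\varrho(z)=\max_\alpha|\operatorname{Re}\alpha(Q_A-Q_{A'})|=O(w^{-1}).
\end{equation}
The maximum principle gives $\varrho\le0$. Therefore $Q_A=Q_{A'}$.

For the second assertion, define the norm over the whole $j$-th interval by
\eqref{eq:norm} with $Q=q$. Near a singular direction, $\Ad S_j^{\pm1}$ adds to
each basis vector a combination of vectors of smaller norm, with coefficients of
absolute value at most one. So the definitions for adjacent intervals agree.
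\end{proof}

Let $\Omega=[-\infty,\infty]^{\BQ[a_1,\ldots,a_\ell]}$, which is a compact
metrizable space. We define
\begin{equation}
\Log:\CB\times(0,\infty)\to\Omega,\qquad
\Log(a,B',\hbar)=\big(\hbar\log|F(a)|\big)_F .
\end{equation}

\begin{lemma}\label{lem:trop}
Let $\nabla_\nu$ and $\nabla'_\nu$ be sequences in the interior of $\CN$, with
$\hbar_\nu,\hbar'_\nu\to0$, whose images under $\Log$ have the same limit. If
$\nabla_\nu$ converges to a point of $\chi^{-1}(A)$, then so does a subsequence
of $\nabla'_\nu$.
\end{lemma}
\begin{proof}
Fix a non-principal ultrafilter. For a sequence of complex numbers put
$|(c_\nu)|=\lim|c_\nu|^{\hbar_\nu}$. The sequences for which this is finite,
modulo those for which it is zero, form a non-archimedean field $\BK$. By Lemma
\ref{lem:WKB}\,(2), the Stokes multipliers of $\nabla_\nu$ are
$e^{O(1/\hbar_\nu)}$, so they define a point $a\in\BK^\ell$. We apply the same
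limit to the Hermitian lengths of flat sections. By Lemma \ref{lem:WKB}, this
gives a norm of type $A$ on $\CS_a$.

Suppose that $\nabla'_\nu$ leaves every compact subset of $\CN$. Choose a
compact neighbourhood of $\chi^{-1}(0)$. By Proposition \ref{prop:BBMY}\,(1)
there is a largest $s_\nu\le1$ for which $s_\nu\cdot\nabla'_\nu$ lies in it.
Then $s_\nu\to0$, and a subsequence of $s_\nu\cdot\nabla'_\nu$ converges to a
point of $\chi^{-1}(A')$ with $A'\ne0$. The scaling keeps the Stokes
multipliers and replaces $\hbar'_\nu$ by $s_\nu^d\hbar'_\nu$. By hypothesis the
multipliers are $e^{O(1/\hbar'_\nu)}$, so they have absolute value at most one
in the field attached to the scaled sequence. Lemma \ref{lem:max} now gives
$A'=0$, a contradiction.

We may therefore assume that $\nabla'_\nu$ converges to a point of some
$\chi^{-1}(A')$. It defines a field $\BK'$, a point $a'$, and a norm of type
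$A'$. By hypothesis, $a$ and $a'$ induce the same seminorm on
$\BQ[a_1,\ldots,a_\ell]$. So $\BK$ and $\BK'$ have a common valued extension in
which $a=a'$. Both norms extend to it, with the same orthogonal bases, and
Lemma \ref{lem:max} gives $A=A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
In \eqref{eq:flag} we may replace the affine subspace by its intersection with
a large closed ball. It is thus enough to show that
$V_C=\ker(V\to H^*(\chi^{-1}(C)))$ is a mixed Hodge substructure for every
compact semialgebraic set $C\subset\CA$. Choose an open neighbourhood $\CO$ of
$\chi^{-1}(C)$ in $\CN$ on which all classes of $V_C$ vanish.

Let $\Omega_1$ be the set of limits of $\Log$ along sequences converging to
points of $\chi^{-1}(C)$. Let $\Omega_2$ be the set of its limits along
sequences outside $\CO$ with $\hbar\to0$. These sets are compact, and they are
disjoint by Lemma \ref{lem:trop}. We cover $\Omega_1$ by finitely many open
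boxes, each defined by finitely many strict inequalities between a coordinate
and a rational number. We choose them so that the boxes defined by the
corresponding weak inequalities do not meet $\Omega_2$.

Let $(F_1,k_1),\ldots,(F_p,k_p)$ be the coordinates and numbers which occur.
Replacing each $F_i$ by a power, we may assume $k_i\in\BZ$. Put
$t=e^{-1/\hbar}$, and consider the morphism
\begin{equation}
\phi:\CB\times\BC^*\to(\BP^1)^p\times\BC^*,\qquad
\phi=(t^{k_1}F_1,\ldots,t^{k_p}F_p,\ t).
\end{equation}
If $\lim\hbar\log|F_i|<k_i$, then $t^{k_i}F_i\to0$. Conversely,
$t^{k_i}F_i\to0$ implies $\lim\hbar\log|F_i|\le k_i$. The same holds for the
opposite inequalities and $\infty$. To each box we attach the subvariety of
$(\BP^1)^p$ on which its coordinates are accordingly $0$ or $\infty$. Let
$\Sigma$ be the union of these subvarieties.

For a neighbourhood $\Sigma'$ of $\Sigma$ and $\epsilon>0$, consider the open
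set $\phi^{-1}(\Sigma'\times(0,\epsilon))$ of $\CN$. It contains all interior
points of some neighbourhood of $\chi^{-1}(C)$, because the boxes cover
$\Omega_1$. It is contained in $\CO$ when $\Sigma'$ and $\epsilon$ are small,
because the closed boxes miss $\Omega_2$. Removing the boundary from an open
subset of $\CN$ does not change its cohomology. Hence $V_C$ is the kernel of
\begin{equation}\label{eq:nearby}
H^*(\CB)\longrightarrow
\varinjlim_{\Sigma',\epsilon}H^*\big(\phi^{-1}(\Sigma'\times(0,\epsilon))\big)
=H^*(\Sigma,\mathcal F),
\end{equation}
where $\mathcal F$ is the complex of nearby cycles of $R\phi_*\BC$ at $t=0$.

By Saito's theory \cite{Sa}, $\mathcal F$ underlies a complex of mixed Hodge
modules, and nearby cycles commute with proper direct images. So
$H^*((\BP^1)^p,\mathcal F)$ is the limit mixed Hodge structure of the constant
family $\CB\times\BC^*$, which is $H^*(\CB)$. The map \eqref{eq:nearby} is the
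restriction to the closed subvariety $\Sigma$. It is therefore a morphism of
mixed Hodge structures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:W}, Deligne's splitting of $H^*(\CB)$ has the form
$V=\bigoplus_kI^{k,k}$. The operator $h'$ which equals $k-n$ on $I^{k,k}$ is
the neutral element of an $\mathfrak{sl}(2)$-triple with raising operator
$\eta$. So is the operator $h$ of Theorem \ref{thm:P}. The difference $h'-h$
thus lies both in the kernel and in the image of $\ad\eta$. Hence it is a sum
of eigenvectors of $\ad h$ with positive eigenvalues.

On the other hand, $h'$ preserves $P$ by Theorem \ref{thm:sub}. Since $h$
splits $P$, the operator $h'-h$ involves only eigenvalues $\le0$ of $\ad h$.
Therefore $h'=h$, and
$P_kV=\bigoplus_{j\le k}I^{j,j}=W_{2k}V=W_{2k+1}V$.
\end{proof}

\begin{remark}
The weight filtration is compatible with the cup product and depends only on
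the braid. It follows that the perverse filtration of $H^*(\Fl_\psi)$ is
multiplicative in every type, and that its graded dimensions are the mixed
Hodge numbers of the braid variety $\CB$.
\end{remark}

\par\bigskip
We have seen that the gauge transformations of a Lax operator in an affine
Borel subalgebra determine the perverse filtration of its Hitchin system, and
that this filtration is the weight filtration of the Stokes data. Ellipticity
was used for the properness of $\chi$ and for the nondegeneracy in Section 3.
Homogeneity was used in the construction of $f$ and in the compactness
argument of Lemma \ref{lem:trop}. We have not treated non-elliptic elements,
or operators with several irregular singular points. It would be interesting
to know whether their B\"acklund transformations can play the same role.

\end{document}
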